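\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Limiting behaviour of the four-dimensional Ricci flow\\ without curvature assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $\tau$-flow $\partial_tg=-2\Ric+\frac1\tau g$, $t\in[0,\infty)$, on a closed four-manifold, with no hypothesis on its curvature or diameter. We show that it subconverges in the pointed Gromov--Hausdorff sense to an orbifold shrinking soliton, and that every bubble at an orbifold point is a Ricci-flat ALE space. If the diameter or the volume is bounded, the soliton is compact and the whole manifold converges to it.
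\end{abstract}

\section{Introduction}

If a Ricci flow on the time interval $[0,\tau)$ is magnified at the parabolic rate, it becomes a \emph{$\tau$-flow}
\[
\partial_tg=-2\Ric+\tfrac1\tau g,\qquad t\in[0,\infty).
\]
The basic result on the limits of such a flow is the following \cite{Se}.

\begin{theorem}[Sesum]\label{sesum}
If a $\tau$-flow on a closed manifold has bounded curvature and bounded diameter, then every sequence $t_i\to\infty$ has a subsequence along which $g(t_i+t)$ converges smoothly, up to diffeomorphisms, to a shrinking soliton.
\end{theorem}

The limit is now known to be unique, and bounds along one sequence of times are enough \cite{SW,Ac,CMZ}. Without the diameter bound one gets pointed convergence \cite{Na,EMT}. If only the scalar curvature is bounded, there is still Gromov--Hausdorff convergence, to a soliton that may be singular \cite{B0,CW,Ha}. For K\"ahler flows that bound is automatic \cite{JS}.

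With no bound at all, Bamler \cite{B2,B3} proved convergence to a singular soliton in a weaker sense, called $\mathbb F$-convergence. In dimension four his limit is an orbifold. Fang and Li \cite{FL} and Li and Wang \cite{LW} obtain Gromov--Hausdorff convergence for a spacetime distance defined by heat kernels. These notions do not control the Riemannian geometry of the small regions that disappear into the orbifold points. At some times $t_i$ such a region could contain long thin tubes, or bubbles of positive scalar curvature, and then $(M,g(t_i))$ need not converge to the soliton.

We show that this never happens. Thus in dimension four both hypotheses of Theorem \ref{sesum} can be dropped, once orbifold limits are allowed. All our orbifolds have isolated singular points. \emph{Orbifold convergence} means pointed Gromov--Hausdorff convergence that is smooth on compact subsets of the regular part. We count $\R^4$ and the cones $\R^4/\Gamma$ among the Ricci-flat ALE orbifolds. The points $p(t)$ below are centers of a conjugate heat flow based at the final time; see Section 2.

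\begin{theorem}[Main Theorem]\label{main}
Let $g(t)$, $t\in[0,\infty)$, be any $\tau$-flow on a closed connected four-manifold $M$. Every sequence $t_i\to\infty$ has a subsequence with the following properties.
\begin{enumerate}
\item[(a)] $(M,g(t_i),p(t_i))$ converges in the orbifold sense to a complete orbifold $(X,h)$ with $\Ric+\nabla^2f=\frac1{2\tau}h$. On the regular part, $g(t_i+t)$ converges smoothly to the flow of this soliton.
\item[(b)] If $x_i$ stays at bounded distance from $p(t_i)$ and $r_i\to0$, then $(M,r_i^{-2}g(t_i),x_i)$ subconverges in the orbifold sense to a Ricci-flat ALE orbifold. If $X$ has a singular point, one of these limits is not flat.
\item[(c)] If $\diam(M,g(t_i))$ or $\Vol(M,g(t_i))$ is bounded, then $X$ is compact, all of $(M,g(t_i))$ converges to $X$ in the Gromov--Hausdorff sense, and the volumes converge.
\end{enumerate}
\end{theorem}

Dimensions two and three are covered by the work of Hamilton and Perelman. We do not obtain the theorem in dimensions $n\ge5$.

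The proof uses the future of the flow as well as its past. Suppose that the outermost bubble at an orbifold point is not Ricci-flat. The entropy bound coming from the past forces the curvature outside the bubble to decay, and this makes a renormalized expander entropy positive. The flow is later close to a flat cone again, so this almost monotone quantity has to come back to zero. Every level that it crosses on the way down is the entropy of an expanding soliton, which contradicts Sard's theorem.

The expander entropy is due to Feldman, Ilmanen and Ni \cite{FIN}. Renormalized functionals on expanders and ALE spaces appear in \cite{DS,DO,LO}, and finite dimensional reductions for expanders in \cite{BC}. That two nearly self-similar scales force a flow to be nearly static is an idea from \cite{B3}. Bubble trees go back to the theory of Einstein metrics \cite{Ba,BKN}. Under a scalar curvature bound, \cite{OA} also attaches an ALE end outside the outermost bubble and studies a renormalized functional; we do not use its results.

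Section 2 collects the tools. Section 3 proves Theorem \ref{main}, and ends with a criterion for smooth convergence.

\section{Preliminaries}

The substitution $\bar g(s)=(1-s/\tau)\,g(-\tau\log(1-s/\tau))$ gives a Ricci flow on $[0,\tau)$. Let $\nu_t$ be a limit of conjugate heat kernel measures whose base times tend to $\tau$. A \emph{center} is a point $p(t)$ with $\int d_{g(t)}^2(p(t),\cdot)\,d\nu_t\le H\tau$, where $H$ is the dimensional constant of \cite{B1}. Centers always exist.

From now on a \emph{sequence of flows} $g_i(t)$ consists of parabolic rescalings of $\bar g$ by factors tending to infinity. We pass to subsequences freely and often omit the index $i$. We write $A\lesssim B$ for $A\le CB$ with $C$ independent of $i$.

For a probability density $u=(4\pi\theta)^{-2}e^{-f}$, Perelman's functional \cite{P} is
\[
\cW(g,u,\theta)=\int\big[\theta(|\nabla f|^2+R)+f-4\big]u\,dV .
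\]
If $u$ solves the conjugate heat equation and $\dot\theta=-1$, then
\begin{equation}\label{mono}
\tfrac{d}{dt}\cW=2\theta\int\big|\Ric+\nabla^2f-\tfrac1{2\theta}g\big|^2u\,dV .
\end{equation}
We use three groups of known facts about sequences of flows.

\smallskip\noindent(P1) On bounded time intervals $R\ge-o(1)$, and $\cW$ is bounded below for bounded $\theta$. So the flows are noncollapsed \cite{P}, and the volume of a fixed set grows by a factor at most $1+o(1)$. The conjugate heat kernel measure $\nu=\nu_{x,t;s}$ has density $\lesssim(t-s)^{-2}$ \cite[Theorem 7.1]{B1}. It satisfies $\mathrm{Var}_\nu(\varphi)\le2(t-s)\int|\nabla\varphi|^2d\nu$ \cite{HN}.

\smallskip\noindent(P2) The \emph{curvature radius} at $(x,t)$ is the largest $\rho$ with $|\Rm|\le\rho^{-2}$ on $B_t(x,\rho)$. By forward and backward pseudolocality (\cite{P,Lu}, \cite[Theorem 2.47]{B3}) and Shi's estimates, $|\nabla^k\Rm|\le C_k\rho^{-2-k}$ on $B_t(x,c\rho)\times[t-c\rho^2,t+c\rho^2]$.

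\smallskip\noindent(P3) Given base points, a subsequence $\mathbb F$-converges to a metric flow (\cite[\S9]{B2}, \cite[Theorems 2.4--2.6, 2.37, 2.46]{B3}). Its regular part $\cR$ is the smooth limit of the regions where the curvature radius and the conjugate heat kernel of the base point stay bounded below. Each slice $\cR_t$ is connected, carries the full mass of all conjugate heat kernels, and has the time slice of the limit as its completion. By the strong maximum principle, $\cR_t$ contains every connected smooth limit region that it meets. Tangent flows at points of the limit, and tangent flows of $\bar g$ along $\nu_t$, are limits of the same kind. In dimension four they are complete orbifold shrinking solitons. The tangent flow at a point is Euclidean only if the point is regular.

\smallskip
Smooth limits have $R\ge0$ and $(\partial_t-\Delta)R=2|\Ric|^2$. So if $R$ vanishes at one point, the limit is Ricci-flat, hence static, on everything connected to that point at the same or earlier times. We refer to this as the \emph{strong maximum principle}.

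Let $\Gamma\subset O(4)$ be a \emph{nontrivial} finite group acting freely on $S^3$. Put $C_\Gamma=(\R^4\setminus0)/\Gamma$, with flat metric $g_0$, radius $r$ and position field $x$, and put $\mu_0=-\log|\Gamma|$. Since $\Gamma$ fixes no nonzero vector, every vector field on an annulus $\{\rho/4\le r\le4\rho\}$ satisfies
\begin{equation}\label{nopar}
\sup|V|\lesssim\rho\sup|\nabla V|
\end{equation}
for metrics that are $C^1$-close to $g_0$ at scale $\rho$.

\begin{definition}
An \emph{$\eta$-neck} $[a,b]$ is an embedding of $\{a\le r\le b\}\subset C_\Gamma$ under which $r^k|\nabla^k(g-g_0)|\le\eta$ for $k\le4$.
\end{definition}

We fix a small $\eta_0>0$ and recall the usual construction of neck coordinates \cite{BKN,Ba}. Suppose that $r^{2+k}|\nabla^k\Rm|\le C_k\omega(r)$ for all $k$ on an $\eta_0$-neck, where $\omega(2r)$ is comparable to $\omega(r)$. On the part where $\omega$ is small there is then another chart, with comparable radius, in which
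\begin{equation}\label{chart}
r^k|\nabla^k(g-g_0)|\le C_k'\,\omega(r).
\end{equation}
One takes equivariant almost Euclidean coordinates on the cover of each dyadic annulus. Consecutive charts differ by an isometry up to $O(\omega)$, and one interpolates. In the same way, overlapping $\eta$-necks join to a $C\eta$-neck.

\begin{lemma}\label{maxwell}
A closed and coclosed two-form $F$ on $\R^4\setminus0$ vanishes if $|F|=o(r^{-4})$ at $0$ and $|F|\to0$ at infinity.
\end{lemma}

\begin{proof}
The self-dual and anti-self-dual parts are closed. By the refined Kato inequality $|F^\pm|^{1/2}$ is subharmonic. Compare it with $\epsilon(1+r^{-2})$.
\end{proof}

\section{Sequential convergence of a four-dimensional $\tau$-flow}

\begin{definition}
A sequence of flows is a \emph{$\Gamma$-sequence} on a time interval $I$ if, under embeddings of an exhaustion of $C_\Gamma$, the metrics $g_i(t)$ converge to $g_0$ smoothly on compact subsets of $C_\Gamma\times I$.
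\end{definition}

A slow magnification at an orbifold point of Bamler's soliton gives a $\Gamma$-sequence on $\R$. Our task is to describe what lies inside it.

\subsection{Convergence near an orbifold point}

\begin{lemma}\label{sep}
Consider a $\Gamma$-sequence on $(-\infty,0]$.
\begin{enumerate}
\item[(a)] For each $\rho>0$ and large $i$, the sphere $\{r=\rho\}$ bounds a compact domain $\Omega(\rho)$ on its inner side, and $\Vol_0\,\Omega(\rho)\lesssim\rho^4$.
\item[(b)] Let $u(t)$ solve the conjugate heat equation, with $u(0)$ a probability density supported in $\Omega(1)$. Then $\cW(g(t),u(t),\theta-t)\ge\mu_0-o(1)$, uniformly for $0<\theta\le1$ and $-1\le t\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U\in[0,1]$ solve the heat equation on $[-1,0]$ and vanish initially on $\{\rho/2\le r\le2\rho\}$. A barrier of the form $\chi(r/\rho)+C(1+t)\rho^{-2}$ gives
\begin{equation}\label{bar}
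U\lesssim\rho^{-2}\quad\text{on }\{r=\rho\}.
\end{equation}

(a) By scaling we take $\rho=1$. Let $\varphi$ be a cutoff supported in $\{\epsilon\le r\le2K\}$ and equal to $1$ on $\{2\epsilon\le r\le K\}$, with $\epsilon$ small and $K$ large. Let $U$ be the heat solution with value $\varphi$ at time $-1$. It converges to the corresponding bounded solution on $C_\Gamma$, so $U(\cdot,0)>1/2$ on $\{r=1\}$.

Suppose $U(y,0)=1/2$. By (P1), the variance of $\varphi$ for $\nu_{y,0;-1}$ is $\lesssim\epsilon^2+K^{-2}$, and the mass of $\{\epsilon\le r\le2\epsilon\}$ is $\lesssim\epsilon^4$. So at least half of the mass lies in $\{K\le r\le2K\}$. By (\ref{bar}) and the maximum principle, $y\in\{K/2\le r\le4K\}$.

Hence $U(\cdot,0)>1/2$ on the component of $M\setminus\{1\le r\le8K\}$ that adjoins $\{r=1\}$. This component cannot adjoin $\{r=8K\}$, where $U$ is small, so it is $\Omega(1)$. Its volume is at most $2\int U\,dV_0\lesssim K^4$.

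(b) By (\ref{mono}) it is enough to treat $t=-1$. There $u\lesssim1$. Its mass in $\Omega(2\epsilon)$ is $\lesssim\epsilon^4$ by (a), and its mass outside $\Omega(K)$ is $\lesssim K^{-2}$ by (\ref{bar}). Since $R\ge-o(1)$, replacing $u$ by $\varphi^2u$ raises the integral defining $\cW$ by an amount that tends to $0$ with $\epsilon$ and $1/K$. Lift $\varphi^2u$ to $\R^4$ and apply the Euclidean logarithmic Sobolev inequality.
\end{proof}

\begin{lemma}\label{orb}
In (P3), suppose that $R$ is bounded on $\cR_t$, uniformly for $t\le t_0$ near $t_0$. Suppose also that $\Ric+\nabla^2f=\lambda g$ on $\cR_{t_0}$, with $|\nabla f|$ bounded on bounded sets. Then the completion $X$ of $\cR_{t_0}$ is an orbifold and $f$ is smooth on it. Each singular point is enclosed, for small $\rho$ and large $i$, by a neck of radius $\rho$ whose inner side has volume $\lesssim\rho^4$. A domain in $X$ with compact boundary and finite volume is bounded.
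\end{lemma}

\begin{proof}
Let $z\in X$ be singular. Every tangent flow at $z$ has $R=0$, so it is a flat cone $\R^4/\Gamma$. Thus the flows, magnified at $z$ with $t_0$ moved to $0$, form a $\Gamma$-sequence on $(-\infty,0)$. Lemma \ref{sep}(a) applies at time $-1$. For large $K$, (P2) keeps $\{r\ge K\}$ regular up to time $0$.

We claim that $\{r\ge2K\}$ stays in $\cR$. Most of $\nu_{z;-1}$ lies in $\Omega(K)$. By (\ref{bar}), the points of $\cR_0$ near $z$ lie in $\Omega(2K)$, and $\nu_{z;t}(\Omega(2K))\ge1/4$ for $-1\le t<0$. So $\cR_t$ meets $\Omega(2K)$. It also meets the complement, because $\Omega(2K)$ has small volume before magnification. Being connected, $\cR_t$ crosses the neck and therefore contains it.

It follows that the magnified limit has $R=0$ on $\{r\ge2K\}$ up to time $0$, and so is still flat at time $0$. Thus at time $t_0$ the point $z$ is enclosed by arbitrarily good necks at all small scales, with the stated volume bound. A path in $\cR_{t_0}$ crosses only finitely many of them. Hence they join to a punctured neighborhood of $z$, on which $r^2|\Rm|\to0$.

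There $d\Rm=0$ and $\dv\,\Rm=\Rm*\nabla f$. Fix a small $\epsilon>0$ and consider
\[
\sup|\Rm|/(r^{-\epsilon}+\kappa r^{-2-\epsilon}).
\]
If this were unbounded as $\kappa\to0$, we could rescale at a maximum point. The limit would be a nonzero tensor whose components are closed and coclosed two-forms bounded by $C(r^{-\epsilon}+r^{-2-\epsilon})$, against Lemma \ref{maxwell}. So $|\Rm|\lesssim r^{-\epsilon}$, with the corresponding derivative bounds. By (\ref{chart}) the metric extends to the local cover in $W^{2,p}$ with $p$ large. The soliton equations in harmonic coordinates make $g$ and $f$ smooth.

Finally, $X$ inherits the logarithmic Sobolev inequality and has bounded scalar curvature. Perelman's argument bounds the volume of unit balls from below, which gives the last assertion.
\end{proof}

\begin{lemma}\label{static}
Suppose that $g_i(t)\to g_0$ smoothly on compact subsets of $\{r\ge K(1+\sqrt{|t|}),\ t<t_1\}$. Then $g_i$ is a $\Gamma$-sequence on $(-\infty,t_1)$.
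\end{lemma}

\begin{proof}
Apply (P3) with a base point in this region. By the strong maximum principle $\cR$ is Ricci-flat. By Lemma \ref{orb} each slice completes to an orbifold, which is flat by analyticity. It contains the end of $C_\Gamma$, so it is $\R^4/\Gamma$. With this identification the motion of the worldlines is a Killing field. It vanishes on the end, hence everywhere.
\end{proof}

\subsection{Decay along the outermost neck}

In this subsection and the next two we fix a $\Gamma$-sequence on $\R$. Let $a_i$ be twice the infimum of those $a$ for which $g_i(0)$ has an $\eta_0$-neck $[a,1]$ overlapping the given annuli. Then $a_i\to0$. Also $a_i>0$, since $S^3/\Gamma$ is not a convex hypersurface of a nearly Euclidean ball.

\emph{We rescale so that $a_i$ becomes $1$.} The old unit of length is now $\Lambda=1/a_i\to\infty$, and the old unit of time is $T=\Lambda^2$. We write $\Omega(\rho)$ for the inner side of $\{r=\rho\}$.

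\begin{lemma}\label{clocks}
Let $g(t)$ be a Ricci flow on $\{1/4\le r\le4\}$, on a time interval of definite length, that is $C^1$-close to $g_0$ and has bounds on all derivatives of its curvature. Let $S_j=\Ric+\nabla^2f_j-\lambda_jg$ for $j=1,2$. Assume that all spatial derivatives of $f_j$ are bounded, that $\lambda_j(t)$ is bounded, and that $|\lambda_1-\lambda_2|\ge c$. Then on $\{1/2\le r\le2\}$, in the later half of the interval,
\[
|\nabla^k\Rm|\lesssim\|S_1\|_{L^2}+\|S_2\|_{L^2},
\]
with norms taken in spacetime. The estimate holds on the whole interval if the $C^{k+2}$ norm of the initial curvature is added on the right.
\end{lemma}

\begin{proof}
Put $V=\nabla(f_1-f_2)/(\lambda_1-\lambda_2)$. Consider a time at which the $S_j$ are small in $L^2$. By interpolation $\nabla V$ is close to $g$, and (\ref{nopar}) applied to $V-x$ gives $|V|\ge c$.

Write $\equiv$ for equality modulo linear differential expressions in $S_1,S_2$ of order at most two, with bounded smooth coefficients. From $\nabla V\equiv g$ we get $\Rm(V,\cdot,\cdot,\cdot)\equiv0$ and $\Ric(V)\equiv0$. We also get $\mathcal L_V\Ric\equiv0$, that is, $\nabla_V\Ric+2\Ric\equiv0$. Next contract
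\[
\nabla_aR_{bc}-\nabla_bR_{ac}\equiv\pm R_{abcd}\nabla^df_1
\]
with $V^a$. This gives $\nabla_V\Ric+\Ric\equiv0$, so $\Ric\equiv0$. In dimension four a curvature tensor is determined by its Ricci tensor and its contraction with one nonzero vector. Hence $\Rm\equiv0$, and
\[
\|\Rm(t)\|_{H^{-2}}\lesssim\|S_1(t)\|_{L^2}+\|S_2(t)\|_{L^2}.
\]
At the remaining times this inequality is trivial. Now regard $(\partial_t-\Delta)\Rm=\Rm*\Rm$ as a linear system and use its interior estimates.
\end{proof}

\begin{lemma}\label{tail}
There are a function $\delta(r)\downarrow0$, numbers $\eta_i\to0$, radii $\Lambda'$ with $\Lambda'/\Lambda\to\infty$, and a chart on $\{L\le r\le\Lambda'\}$ with $L$ fixed, in which
\[
r^k|\nabla^k(g(0)-g_0)|\le C_k\,\omega(r),\qquad\omega(r)=\delta(r)/r+\eta_i .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a test density.} Cut $g(0)-g_0$ off near the two ends of the neck, keeping it on $\{L\le r\le\Lambda/2\}$, and lift the result to a $\Gamma$-invariant metric on $\R^4$. Its Ricci--DeTurck flow $g_0+h$ exists for all time \cite{SSS,KL}. With $q=1+r^2+t$ it satisfies $|\nabla^kh|\lesssim\eta_0q^{-k/2}$ for $k\le2$. So its scalar curvature and its DeTurck field $Y$ satisfy $|R|+|Y|^2\lesssim\eta_0/q$.

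Let $\tilde u$ be the value at time $0$ of the conjugate heat kernel of the associated Ricci flow, based at the origin at time $\theta$, where $L^2\ll\theta\ll T$. On $[\theta/2,\theta]$ the geometry is bounded at scale $\sqrt\theta$. The maximum principle therefore gives
\begin{equation}\label{up}
\tilde u\lesssim\theta^{-2}\exp\int_0^\theta\sup|R|\,dt .
\end{equation}
Perelman's lower bound by the reduced distance, evaluated on a straight path, gives
\begin{equation}\label{low}
\tilde u\gtrsim\theta^{-2}\exp\Big(-C\int_{\rm path}(|R|+|Y|^2)\,dt\Big)\quad\text{for }r\le10\sqrt\theta .
\end{equation}
In particular $\tilde u$ is comparable to $\theta^{-2}$ on $\{\sqrt\theta/10\le r\le10\sqrt\theta\}$. The upper bound here follows from local estimates, as the total mass is $1$.

Let $\varphi$ be a cutoff that rises on $\{L\le r\le2L\}$ and falls on a dyadic annulus between $10\sqrt\theta$ and $\Lambda/2$. We can choose an annulus of mass $\lesssim1/\log(T/\theta)$. Let $u$ be the normalization of $\varphi^2\tilde u$ on $M$, and let $m\le1/|\Gamma|$ be the mass before normalization. Then $m\gtrsim1$. Perelman's inequality $\theta(2\Delta f-|\nabla f|^2+R)+f-4\le0$ holds for $\tilde u$ \cite{P,CTY}. Multiplying it by $\varphi^2\tilde u$ and integrating by parts, we get
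\[
\cW(g(0),u,\theta)\le\log m+\frac1m\int\big(4\theta|\nabla\varphi|^2-\varphi^2\log\varphi^2\big)\tilde u .
\]
Now evolve $u$ backward along the actual flow, and put $S_\theta=\Ric+\nabla^2f-\frac{g}{2(\theta-t)}$. By (\ref{mono}) and Lemma \ref{sep}(b),
\begin{equation}\label{diss}
\theta\int_{-\theta}^0\!\int|S_\theta|^2u\,dV\,dt\ \lesssim\ \theta\sup_{r\le2L}\tilde u+\frac1{\log(T/\theta)}+o(1).
\end{equation}
On annuli where $\tilde u$ is comparable to $\theta^{-2}$, local estimates keep $u$ comparable to $\theta^{-2}$ for $-cr^2\le t\le0$. They also bound all derivatives of $f$ at scale $r$.

\emph{Step 2: a first rate.} For small $\eta_0$, (\ref{up}) gives $\tilde u\lesssim\theta^{-3/2}$. Apply Lemma \ref{clocks} at scale $\rho$, with $\theta=\rho^2$ and $\theta=2\rho^2$. This yields
\[
r^{2+k}|\nabla^k\Rm|\lesssim r^{-1/2}+o(1)
\]
at time $0$, uniformly for $r=o(\Lambda)$. At radii comparable to $\Lambda$ the same holds by the definition of a $\Gamma$-sequence. So it holds up to a radius $\Lambda'$ with $\Lambda'/\Lambda\to\infty$ slowly.

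\emph{Step 3: the rate $O(1/r)$.} Repeat Step 1 in the better chart (\ref{chart}), with a larger fixed $L$. The function $|h|^2$ is a subsolution of $\partial_t-g^{ab}\partial_a\partial_b$ \cite{SSS}, and $q^{-1/2}$ is a supersolution. Hence $|h|\lesssim q^{-1/4}+o(1)$, and by interior estimates
\[
|R|+|Y|^2\lesssim q^{-5/4}+o(1)q^{-1}.
\]
Fix $\theta$ and let $i\to\infty$. By (\ref{up}) and (\ref{low}), $\tilde u$ is now comparable to $\theta^{-2}$ on all of $\{r\le10\sqrt\theta\}$, and the right side of (\ref{diss}) is $O(1/\theta)$. So by Lemma \ref{clocks} the limit flow satisfies $|\nabla^k\Rm|\lesssim r^{-3-k}$ on $D=\{r\ge L_1,\ -cr^2\le t\le0\}$, for some $L_1$.

\emph{Step 4: the rate $o(1/r)$.} Let $\theta\to\infty$ in (\ref{diss}). We obtain a function $f$ on $D$, with derivatives bounded at scale $r$, such that $S=\Ric+\nabla^2f$ lies in $L^2(D)$.

Rescale the limit flow by radii $\rho_j\to\infty$. The metrics tend to $g_0$, the tensors $\rho_j\Rm$ converge to some $F$ with $|F|\lesssim r^{-3}$, and $\rho_jS\to0$ in $L^2_{\rm loc}$. By (\ref{nopar}), $\nabla f\to0$. Since $d\Ric=dS+\Rm*\nabla f$, the components of $F$ are closed and coclosed two-forms. At time $0$ they are defined on all of $\R^4\setminus0$, so $F=0$ by Lemma \ref{maxwell}.

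Thus the limit has $|\nabla^k\Rm|=o(r^{-3-k})$ at time $0$. We use this bound up to a radius that tends slowly to infinity, and Step 2 beyond it. The lemma follows from (\ref{chart}).
\end{proof}

We enlarge $\delta$ and $\eta_i$ so that the following conditions hold:
\[
r|\delta'|+r^2|\delta''|\le\delta/100,\qquad T|\log\eta_i|=o(\Lambda'^2),
\]
and $r^2|\Rm|\le\eta_i$ on $\{r=\Lambda'\}$ for $0\le t\le10T$. All times below lie in this range.

\begin{claim}\label{vol}
$\Vol_t\,\Omega(\rho)\lesssim\rho^4$ for $L\le\rho\le\Lambda'$ and $t\ge0$.
\end{claim}

\begin{proof}
By (P1) it is enough to bound $\Vol_0\,\Omega(L)$. If this is unbounded, choose $L_i\to\infty$ slowly with $L_i^{-4}\Vol_0\,\Omega(L)\to\infty$, and rescale by $L_i$. The slices at time $0$ converge to $C_\Gamma$. By (P2), the strong maximum principle and Lemma \ref{static}, we have a $\Gamma$-sequence on $(-\infty,0)$. Lemma \ref{sep}(a) at time $-1$ gives a contradiction.
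\end{proof}

We turn to positive times. Fix $K$ so large that, by (P2), the flow on $\{r\ge K\sqrt{1+t}/100\}$ is close to $g_0$ and has bounded geometry at scale $r$. For $s\ge1$ put
\[
\beta(s)=\sup\{s|\Rm|(y,t):\ r(y)=K\sqrt s,\ 0\le t\le s\}\lesssim1 .
\]

\begin{lemma}\label{ext}
Let $\sigma\ge1$, $s=\sigma+t$ and $\beta_*=\sup_{[\sigma,s]}\beta$. For $2K\sqrt s\le r\le\Lambda'/2$,
\[
r^k|\nabla^k(g(t)-g_0)|\lesssim\omega(r)+\beta_*e^{-r^2/6s}.
\]
\end{lemma}

\begin{proof}
On $\{K\sqrt s\le r\le\Lambda'\}$ the function $|\Rm|$ is a subsolution of $\partial_t-\Delta-Cr^{-2}$. Both $e^{C't/r^2}\omega/r^2$ and $s^{-1}e^{-r^2/5s}$ are supersolutions, if first $C'$ and then $K$ are large. So
\[
|\Rm|\lesssim\omega/r^2+\beta_*s^{-1}e^{-r^2/5s}.
\]
Local linear estimates give the same bound for $r^k\nabla^k\Rm$, with $6$ in place of $5$. Integrate $\partial_tg=-2\Ric$.
\end{proof}

\subsection{The expander entropy and its minimizers}

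Let $\hat M$ be obtained by attaching the infinite end of $C_\Gamma$ to $\Omega(L)$. Let $g$ be a metric on $\hat M$ and $\psi$ a smooth function, equal to $g_0$ and $r^2/4$ for large $r$. For $b\ne0$ put
\[
Q(v)=v^2\log v^2-v^2+1\ge0,\qquad P=R-2b\Delta\psi+4b+b^2(\psi-|\nabla\psi|^2),
\]
\begin{multline*}
J_b(g,v)=\int\big(4|\nabla v|^2+bQ(v)+Pv^2\big)e^{b\psi}dV\\
-b\Big(\int e^{b\psi}dV-\int_{C_\Gamma}e^{br^2/4}dV_0\Big).
\end{multline*}
The function $P$ has compact support, and the two infinite volumes cancel on the flat end. Write $u=(b/4\pi)^2v^2e^{b\psi}=(b/4\pi)^2e^{-f}$. An integration by parts identifies $|b|J_b/(4\pi)^2$ with
\begin{equation}\label{forms}
\begin{aligned}
&\textstyle\int[s(|\nabla f|^2+R)-f+3]u&&\text{if }b=1/s,\\
&\textstyle\int[\theta(|\nabla f|^2+R)+f-3]u&&\text{if }b=-1/\theta,
\end{aligned}
\end{equation}
renormalized to vanish on the flat cone with $v=1$. In particular it depends on $\psi$ and $v$ only through $u$.

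The flat cone is a critical point. So on the end, with $h=g-g_0$ and $w=v-1$, the integrand of $J_b$ is a divergence, linear in $h$, plus
\begin{multline}\label{quad}
e^{br^2/4}\Big[4|\nabla w|^2+bQ(v)+O(|\nabla h|^2)\\
+O\big((|h|+|w|)(|\nabla^2h|+|b|r|\nabla h|+(|b|+b^2r^2)|h|)\big)\Big].
\end{multline}
This formula also defines $J_b$ when $h$ only decays rapidly.

We define
\[
\Phi(g,s)=\frac1{(4\pi)^2s}\inf\big\{J_{1/s}(g,v):\ v\ge0,\ v-1\in H^1(e^{\psi/s}dV)\big\}.
\]
The direct method gives a minimizer, which is unique by convexity in $v^2$. It is smooth and positive, and it tends to $1$ at infinity. With $b=1/s$ and $\Delta_\psi=\Delta+b\nabla\psi\cdot\nabla$, it satisfies
\begin{equation}\label{EL}
-4\Delta_\psi v+Pv+bv\log v^2=0 .
\end{equation}
Equivalently, $s(2\Delta f-|\nabla f|^2+R)-f+4=0$.

We apply this to truncations of our flow. Let $Z_0$ be large, let $\sigma_0$ be large depending on $Z_0$, and set
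\[
Z(s)=\big(Z_0^{-1}(s/\sigma_0)^{-1/8}+\eta_i^{1/2}\big)^{-1},\qquad A(s)=2\sqrt{\log Z(s)} .
\]
We may assume that $A\ge5K$ and $Z\omega(\sqrt s)\le1$ for $s\ge\sigma_0$. Fix a cutoff $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $\sigma\ge\sigma_0$ and $s=\sigma+t$ put
\[
\hat g(t)=g_0+\chi\big(r/\sqrt s-A(s)\big)(g(t)-g_0),\qquad\Phi_\sigma(t)=\Phi(\hat g(t),s).
\]
Here $\hat g=g$ on $\Omega(A\sqrt s)$. Let $v$, $u$, $f$ refer to the minimizer, and let $S=\Ric+\nabla^2f+\hat g/2s$. We use two choices of $\psi$: one that vanishes on $\Omega(2K\sqrt s)$ and equals $r^2/4$ for $r\ge4K\sqrt s$, and one that vanishes on a fixed domain only. They differ by $O(s)$, so they change $v$ by a bounded factor. Constants are independent of $Z_0$, $\sigma_0$ and $\sigma$ unless we say otherwise.

\begin{lemma}\label{mini}
\begin{enumerate}
\item[(a)] $v\lesssim1$. At points of $\Omega(\rho\sqrt s)$ with curvature radius at least $\sqrt s/\rho$, we have $v\ge c(\rho)$, and all derivatives of $f$ are bounded at scale $\sqrt s$.
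\item[(b)] $\Phi_\sigma$ is locally Lipschitz, and almost everywhere
\[
\Phi_\sigma'\ge s\int|S|^2u-\frac Cs\big(Z^2\omega(\sqrt s)^2+Z^{-1/4}\beta_*^2\big).
\]
\item[(c)] Fix $\sigma$ and a bounded range of $t$, and take the second choice of $\psi$. For large $i$ we have $|w|\lesssim A^4\delta(r)/r$ outside a fixed domain. The domain and the constant depend on the range of $t$ but not on $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) With the first choice of $\psi$, (P1) and Lemma \ref{ext} give $P\ge-C/s$. So (\ref{EL}) at a maximum gives $v\lesssim1$. On a ball of bounded geometry, touch $v$ from below by a multiple of the first Dirichlet eigenfunction of $-4\Delta_\psi+P$. At the point of contact (\ref{EL}) gives $\log v^2\ge-C$, which bounds that multiple from below. Elliptic estimates give the rest.

(b) We have $\partial_t\hat g=-2\Ric(\hat g)+E$, where $E$ is supported in $\{A\le r/\sqrt s\le A+1\}$. By Lemma \ref{ext},
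\[
|E|\lesssim s^{-1}A^C\big(\omega(\sqrt s)+\beta_*e^{-A^2/6}\big).
\]
As an infimum of smooth functions, $\Phi_\sigma$ can be differentiated almost everywhere at the minimizer. By (\ref{forms}) and (\ref{EL}), a compactly supported variation $k$ of the metric changes $\Phi$ by $-s\int\langle S,k\rangle u$.

Since $\Phi$ is invariant under scaling and diffeomorphisms, we may keep $s$ fixed and take $k=-2(\Ric-\nabla^2\psi/s+\hat g/2s)+E$, which has compact support. By (\ref{EL}), $\dv(Su)=0$. On the flat end, $w$ and its derivatives lie in $L^2(e^{\psi/s})$. So we may integrate by parts and replace $-\psi/s$ by $f$. This gives
\[
\Phi_\sigma'=2s\int|S|^2u-s\int\langle S,E\rangle u\ge s\int|S|^2u-\frac s4\int|E|^2u .
\]
On the support of $E$ we have $u\lesssim s^{-2}e^{(A+1)^2/4}$. Since $Z=e^{A^2/4}$, the estimate follows.

(c) Lemma \ref{ext}, applied with $1$ in place of $\sigma$, gives $|P|\lesssim A^4\delta/r^3$ outside a fixed domain. The term $v\log v^2$ has the sign of $w$, so $-\Delta_\psi|w|\lesssim|P|$. Also $-\Delta_\psi(\delta/r)\gtrsim\delta/r^3$. Apply the maximum principle.
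\end{proof}

\begin{lemma}\label{init}
For each fixed $\sigma\ge\sigma_0$, we have $\liminf_i\Phi_\sigma(0)\ge-CZ_0^2\delta(\sqrt{\sigma_0})^2/\sigma_0$.
\end{lemma}

\begin{proof}
Put $b=1/\sigma$, $\delta=\delta(\sqrt\sigma)$ and $Z=Z(\sigma)$, and take the second choice of $\psi$. Let $v'=1+\chi(r/\sqrt\sigma-1)w$. We compare $J_b(\hat g,v)$ with $J_{-b}(g,v')$ in three regions.

On a fixed domain $\Omega(L_1)$ the integrals differ by $O(b)$. Indeed, the terms $4|\nabla v|^2+Rv^2$ agree where $\psi=0$, the function $v$ is bounded, and so is the volume, by Claim \ref{vol}. The boundary terms at $r=L_1$ produced by the divergences also differ by $O(b)$.

On $\{L_1\le r\le\sqrt\sigma\}$, Lemmas \ref{tail} and \ref{mini}(c) bound $h$ and $w$ by $CA^4\delta(r)/r$, with derivatives at scale $r$. The expressions (\ref{quad}) for $b$ and $-b$ differ by $O(bA^8\delta(r)^2r^{-2})$, whose integral is $O(A^8\delta^2)$.

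On $\{r\ge\sqrt\sigma\}$ we drop the first two terms of (\ref{quad}) from $J_b$, as they are nonnegative. Everything that remains, in both functionals, is $O(Z^2\delta^2)$. Hence
\[
J_b(\hat g,v)\ge J_{-b}(g,v')-CZ^2\delta^2-o(1).
\]
Here the Gaussian in $J_{-b}$ is cut off at a large radius, which we send to infinity after $i$.

Let $m$ be the mass of the density $u$ belonging to $v'$. Then $|m-e^{\mu_0}|\lesssim A^4\delta/\sqrt\sigma$. By (\ref{forms}) and Lemma \ref{sep}(b),
\[
\frac{b}{(4\pi)^2}J_{-b}(g,v')\ge m(\mu_0-\log m)+m-e^{\mu_0}-o(1)\ge-C(m-e^{\mu_0})^2-o(1).
\]
So $\Phi_\sigma(0)\ge-CZ^2\delta^2/\sigma-o(1)$. Finally, $Z^2\delta^2/\sigma\le Z_0^2\delta(\sqrt{\sigma_0})^2/\sigma_0$.
\end{proof}

\subsection{Solitons in the limit}

Let $\mathcal E$ be the class of orbifolds $(X,g,f)$ with the following properties. The space $X$ is the union of a compact set and an end of $C_\Gamma$. All derivatives of $g-g_0$ and of $f+r^2/4$ are $O(e^{-r^2/7})$. Finally,
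\[
\Ric+\nabla^2f+g/2=0,\qquad R+|\nabla f|^2+f=0 .
\]
The \emph{entropy} of such an expander is $J_1(g,v)/(4\pi)^2$, where $v^2e^\psi=e^{-f}$.

\begin{lemma}\label{sard}
The entropies of the members of $\mathcal E$ form a set of measure zero.
\end{lemma}

\begin{proof}
Fix a member, and let $H^k$ be the Sobolev spaces for the growing weight $e^{-f}$. Integration by parts with $\Delta_ff=f-2$ shows that multiplication by $r$ maps $H^{k+1}$ to $H^k$. So the inclusion $H^{k+1}\subset H^k$ is compact. For large $k$, $H^k$ is an algebra. Bochner's formula gives $\|\cdot\|_{H^{k+2}}\lesssim\|\Delta_f\cdot\|_{H^k}+\|\cdot\|_{H^0}$.

Fix a large $k$. By (\ref{quad}), $J_1$ is a smooth function of $(g',f')=(g+h,f+\phi)$ for small $(h,\phi)\in H^k$. Consider the smooth map
\[
G(h,\phi)=\big(\Ric'+\nabla'^2f'+g'/2,\ \ 2\Delta'f'-|\nabla f'|^2+R'-f'+4,\ \ \dv_fh\big)
\]
into $H^{k-2}\times H^{k-2}\times H^{k-1}$. Put $\tilde\phi=\phi-\frac12\mathrm{tr}\,h$. Up to derivatives of $\dv_fh$, the first two components of $dG$ at $0$ are
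\[
-\tfrac12\Delta_fh+\Rm*h+\nabla^2\tilde\phi\qquad\text{and}\qquad2\Delta_f\tilde\phi-\tilde\phi .
\]
So $dG$ has finite dimensional kernel and closed range. By the implicit function theorem, the small zeros of $G$ lie on a finite dimensional smooth submanifold. They are critical points of $J_1$, hence of its restriction to that submanifold. By Sard's theorem their values have measure zero.

Next we bring every member of $\mathcal E$ that is $H^{k+2}$-close to $(g,f)$ into the gauge $\dv_fh=0$. We pull it back by $\exp V$, with $V$ small in $H^{k+1}$. The linearized equation for $V$ is
\[
\Delta_fV+\nabla\dv_fV-V/2=\xi .
\]
The operator is self-adjoint and negative definite, so there is a unique weak solution. Applying $\dv_f$ gives $(2\Delta_f-1)\dv_fV=\dv_f\xi$. This shows that the operator is an isomorphism from $H^{k+1}$ to $H^{k-1}$, and the implicit function theorem provides $V$. The path of pullbacks by $\exp(tV)$ consists of critical points, so the entropy does not change.

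Thus each member has a neighborhood whose entropies have measure zero. There are countably many diffeomorphism types of orbifolds with a parametrized end, and for each type the members lie in a separable space. So countably many such neighborhoods cover $\mathcal E$.
\end{proof}

By Lemma \ref{ext}, the flows converge as $i\to\infty$ to a smooth flow on the exterior region $\{r\ge K\sqrt{1+t},\ t\ge0\}$. The next statement is the heart of the proof.

\begin{proposition}\label{flat}
This exterior limit is Ricci-flat for all $t\ge0$.
\end{proposition}

\begin{proof}
Suppose not. By the strong maximum principle, there is an interval $I=[t_*,t_*+1]$ on which $R>0$ throughout the exterior.

\emph{Step 1: a gain of entropy.} For each $Z_0$ there is $c>0$ such that, for $\sigma=\sigma_0$ large,
\begin{equation}\label{gain}
\liminf_i\int_Is\int|S|^2u\,dV\,dt\ge c/\sigma_0 .
\end{equation}
Indeed, by Lemma \ref{mini}(c) we have $1/2\le v\le2$ outside a domain that does not depend on $\sigma_0$, and so $su\gtrsim1/\sigma_0$ there. If (\ref{gain}) fails along $\sigma_0\to\infty$, then at some time in $I$ the limit satisfies $\Ric+\nabla^2f=0$ near infinity, with $\nabla f\to0$. Then $R+|\nabla f|^2$ is constant, hence zero. This contradicts $R>0$.

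\emph{Step 2: the entropy stays positive.} Put
\[
B=\sup_{s\ge\sigma_0}\lim_i\beta(s),\qquad\mathfrak m=\sup_{\sigma\ge\sigma_0,\,t\ge0}\limsup_i\Phi_\sigma(t),
\]
and let $\mathfrak m'$ be the point of $[0,1]$ nearest to $\mathfrak m$. For a suitable $C$, put
\[
\mathfrak e=C\big(Z_0^2\delta(\sqrt{\sigma_0})^2/\sigma_0+Z_0^{-1/4}B^2\big).
\]
In the limit $i\to\infty$, the integral of the error term in Lemma \ref{mini}(b) over any bounded time interval is at most $\mathfrak e$, for every $\sigma\ge\sigma_0$. Also $\Phi_\sigma(0)\ge-\mathfrak e$ by Lemma \ref{init}. So in the limit
\begin{equation}\label{budget}
\int_0^t s\int|S|^2u\le\mathfrak m+2\mathfrak e\qquad\text{for all }\sigma\ge\sigma_0,\ t\ge0 .
\end{equation}

For $s_1\ge\sigma_0$, apply Lemma \ref{clocks} at scale $K\sqrt{s_1}$ on the time interval $[0,s_1]$. Use the minimizers for $\sigma=s_1$ and $\sigma=2s_1$, which have the required bounds by Lemma \ref{mini}(a). The initial curvature is controlled by Lemma \ref{tail}. Together with (\ref{budget}) and $B\lesssim1$, this gives $B^2\lesssim\mathfrak m'+\mathfrak e$. We now fix $Z_0$ so large that
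\[
\mathfrak e\le\mathfrak m'/20+CZ_0^2\delta(\sqrt{\sigma_0})^2/\sigma_0 .
\]
This fixes $c$ in (\ref{gain}). Since $\delta\to0$, we can then fix $\sigma_0\ge c$ so that the last term is at most $c/(100\sigma_0)$. By (\ref{gain}) and (\ref{budget}), $\mathfrak m\ge c/\sigma_0-2\mathfrak e$. It follows that $\mathfrak m'>0$ and $\mathfrak e<\mathfrak m'/4$.

Choose $\sigma$, a time, and a subsequence for which $\Phi_\sigma$ exceeds $\mathfrak m'/2$. Then $\liminf_i\Phi_\sigma(t)\ge\mathfrak m'/4$ at every later fixed time. We keep this $\sigma$. There are therefore $\kappa>0$ and $t_i\to\infty$, with $t_i<T$, such that $\Phi_\sigma(t_i)\ge\kappa$. For $t\ge t_i$ we have, uniformly as $i\to\infty$,
\begin{equation}\label{small}
Z^2\omega(\sqrt s)^2+Z^{-1/4}\to0 .
\end{equation}

\emph{Step 3: the entropy returns to zero.} Rescale by $T$. On the time interval $[1,4]$ the flow tends to the flat cone, since we started with a $\Gamma$-sequence on $\R$. Use a test function with $u=0$ on $\Omega(\rho)$ and $u$ equal to the flat density outside $\Omega(2\rho)$. The domain $\Omega(2\rho)$ contributes $O(\rho^2)+o(1)$, by Claim \ref{vol}.

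By Lemma \ref{ext} and (\ref{small}), for every $N$,
\begin{equation}\label{tight}
\lim_{\rho'\to\infty}\limsup_i\int_{r\ge\rho'}r^N\big(|h|^2+|\nabla h|^2+|\nabla^2h|^2\big)e^{r^2/4s}\,dV=0,
\end{equation}
where $h=\hat g-g_0$. So by (\ref{quad}) the exterior contributes $o(1)$. Hence $\limsup_i\Phi_\sigma\le0$, uniformly on $[T,4T]$.

\emph{Step 4: every level is the entropy of an expander.} Fix $\ell\in(0,\kappa)$. Let $t_i'\in[t_i,T]$ be the last time before $4T$ at which $\Phi_\sigma=\ell$. Afterwards $\Phi_\sigma<\ell$. By Lemma \ref{mini}(b) and (\ref{small}), on $[t_i',2t_i']$ we have $\Phi_\sigma\to\ell$ uniformly and $\int s\int|S|^2u\to0$.

Rescale by $t_i'$, and apply (P3) with a base point in the exterior at time $3$. By Lemma \ref{mini}(a), for almost every $t\in[1,2]$ the minimizers subconverge smoothly on $\cR_t$ to a solution of $\Ric+\nabla^2f+g/2t=0$. By (\ref{EL}), $t(R+|\nabla f|^2)=-f$. Since $v\lesssim1$ and $R\ge0$, both $R$ and $|\nabla f|$ are uniformly bounded on the part of $\cR_t$ inside any fixed sphere $\{r=\rho\}$. Outside such a sphere the curvature is bounded. By continuity $R$ is bounded for all $t\in[1,2]$.

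So Lemma \ref{orb} applies at one of these good times, which we rescale to $1$. The completion $X$ is an orbifold, and its inner part is compact by Claim \ref{vol}. By Lemma \ref{ext}, all derivatives of $g-g_0$ are $O(e^{-r^2/6})$. The field $\nabla f+x/2$ has derivative $O(r^Ce^{-r^2/6})$. It therefore tends to a $\Gamma$-invariant vector, which is $0$. The identity $f=-R-|\nabla f|^2$ then gives the decay of $f+r^2/4$. Thus $X\in\mathcal E$.

It remains to see that the entropy of $X$ is $\ell$. Cut the limit minimizer off near the orbifold points, and cut $w$ off near infinity. Using this as a test function, as in Step 3, shows that $\ell$ is at most the entropy of $X$.

For the reverse inequality, the integrands of $J_1$ converge on compact subsets of the regular part. Near the orbifold points they are at least $-C$, on domains of volume $\lesssim\rho^4$. Far out, $v\lesssim1$ gives $Q(v)+P(v^2-1)\ge-CP^2$. So by (\ref{quad}) and (\ref{tight}) the far end can only lower the integral by an arbitrarily small amount. Hence $\ell$ is at least the entropy of $X$.

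Every $\ell\in(0,\kappa)$ is thus the entropy of a member of $\mathcal E$. This contradicts Lemma \ref{sard}.
\end{proof}

We return to the original units.

\begin{proposition}\label{tree}
For a $\Gamma$-sequence on $\R$, the slices $g_i(0)$ subconverge in the orbifold sense to $\R^4/\Gamma$. If $x_i$ tends to the vertex and $r_i\to0$, then $(M,r_i^{-2}g_i(0),x_i)$ subconverges in the orbifold sense to a Ricci-flat ALE orbifold. At least one such limit is not flat.
\end{proposition}

\begin{proof}
We use induction on $|\Gamma|$. Rescale by $a_i$, and apply (P3) with a base point in the exterior at time $1$. By Proposition \ref{flat} and the strong maximum principle, $\cR$ is Ricci-flat. By Lemma \ref{orb}, Claim \ref{vol} and Lemma \ref{tail}, the completion $X$ of $\cR_0$ is a Ricci-flat ALE orbifold asymptotic to $C_\Gamma$.

If $X$ were flat, it would be $\R^4/\Gamma$. Its chart would join the chart of Lemma \ref{tail} to give an $\eta_0$-neck $[a_i/4,1]$, against the choice of $a_i$. So $X$ is not flat. By the rigidity case of the Bishop--Gromov inequality, the group $\Gamma'$ at any singular point of $X$ has $|\Gamma'|<|\Gamma|$.

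For small $|t|$, (P2) shows that the flows converge outside the $K\sqrt{|t|}$-neighborhood of the singular points, for some $K$. This region is connected to the exterior, so the limit is static on it. By Lemma \ref{static}, every sufficiently slow magnification at a singular point is a $\Gamma'$-sequence on $\R$. The inductive hypothesis applies to it; if $X$ is smooth, there is nothing to apply. Hence the domains at the singular points shrink to points, and $a_i^{-2}g_i(0)$ converges to $X$ in the orbifold sense. In particular $\diam\,\Omega(La_i)\lesssim a_i$, and with Lemma \ref{tail} this gives the first assertion.

For the second, let $d_i=r(x_i)$ if $x_i$ lies on the neck, and $d_i=a_i$ if it lies further inside. If $r_i\gtrsim d_i$, the limit is $\R^4/\Gamma$ or a multiple of $X$, according as $r_i/a_i$ is unbounded or bounded. If $r_i\ll d_i$ and $d_i\gg a_i$, the limit is $\R^4$ by Lemma \ref{tail}. In the remaining case $x_i$ tends to a point of $X$. At a regular point the limit is $\R^4$, and at a singular point the inductive hypothesis applies.
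\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (P3), a subsequence of $g(t_i+t)$ converges smoothly on the regular part to the flow of a complete orbifold soliton $X$. The measures $\nu_t$ converge there without loss of mass, so the centers stay at bounded distance from the regular part. At each singular point of $X$, a slow magnification is a $\Gamma$-sequence on $\R$. By Lemma \ref{sep}(a) and Proposition \ref{tree}, a small sphere around that point bounds in $M$ a domain of small volume and small diameter. These domains and the image of the regular part cover every bounded ball around $p(t_i)$. This proves (a), and Proposition \ref{tree} gives (b).

In (c), $X$ has finite diameter or finite volume. A noncompact limit soliton has infinite volume \cite{CMZ2}, so $X$ is compact in both cases. Since $M$ is connected, the regions just described cover all of $M$.
\end{proof}

\subsection{Some consequences}

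By part (c), a four-dimensional $\tau$-flow with bounded volume has bounded diameter. By part (b), such a flow satisfies $\Vol B(x,r)\ge cr^4$ for all points, all times and all $r\le1$. Also $\rho^2|\Ric|\to0$ as the curvature radius $\rho$ tends to $0$. All three statements follow by contradiction along a sequence of times.

Smooth convergence can now be recovered from very little information.

\begin{corollary}
Let $g(t)$ be a $\tau$-flow on a closed connected four-manifold. Suppose that along one sequence $t_i\to\infty$ the diameter or the volume is bounded, and $|\Rm|\le C(1+|\Ric|)$. Then the curvature and the diameter are bounded for all time, and $g(t)$ converges smoothly, up to diffeomorphisms, to a single shrinking soliton. The curvature condition holds if, at the times $t_i$, the sectional curvature is bounded below or the Weyl tensor is bounded.
\end{corollary}

\begin{proof}
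The condition makes every limit in Theorem \ref{main}(b) flat. So $X$ is smooth and compact. A flow with one smooth compact tangent flow has all the stated properties \cite{CMZ}.
\end{proof}

Two questions remain. We have not shown that bounded diameter forces bounded scalar curvature, as happens for K\"ahler flows. We also do not know whether Theorem \ref{main}(a) holds for $n\ge5$, with singular solitons in place of orbifolds. There the tangent cones need not be flat, and Lemma \ref{sard} would be needed for expanders with non-isolated singularities.

\end{document}
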